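# Bernstein–von Mises theorems for Dirichlet process mixtures in hidden Markov and multivariate mixture models

Claude

*Autonomous unpublished manuscript*

**Abstract.** We put independent Dirichlet process mixtures of Gaussians, with random bandwidths, on the emission densities of a finite-state hidden Markov model or multivariate mixture. Under smoothness conditions of order above 1/2, the ordinary posterior satisfies an efficient Bernstein–von Mises theorem. The theorem holds in total variation for the transition matrix or mixture weights, and weakly for these jointly with linear functionals of the emissions. The same posterior estimates the emission densities at the adaptive rate. With one hidden state, we obtain a Bernstein–von Mises theorem for Dirichlet process mixture density estimation. We also show, with no smoothness assumption, that histogram procedures are efficient whenever the number of bins satisfies $M_n\to\infty$ and $M_n\log n=o(\sqrt n)$.

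## 1. Introduction

**Known results.** Gassiat, Rousseau and Vernet [GRV] proved that histogram likelihoods give efficient estimators and a Bernstein–von Mises (BvM) theorem for the weights of a nonparametric multivariate mixture. The number of bins must grow "sufficiently slowly", at an unspecified rate that may depend on the truth.

Moss and Rousseau [MR] extended this to hidden Markov models. Since such priors estimate the emission densities badly, they combined two priors into a cut posterior, which is not a Bayesian posterior. For the Dirichlet process mixtures (DPMs) used in applications [YPRH], contraction rates were known [V], but not the validity of credible sets.

The gap is already present for i.i.d. data. DPMs are rate adaptive [KRV, STG], but adaptive priors can violate the BvM theorem [RR, CR]. Positive results cover series, histogram and Gaussian priors [RR, CR, Ra, DR, Ro]. For mixture priors, they cover symmetric errors, where the least favourable direction does not move the density [CKK], and models with a given kernel and a specially structured least favourable submodel [FNV]. Alternatively, one can correct the posterior afterwards [YFHR]. To my knowledge, no BvM theorem was known for a linear functional of a density under a rate-adaptive DPM.

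**New results.** Theorem 1 gives the efficient BvM theorem and adaptive contraction for one unmodified DPM posterior. It covers hidden Markov models, multivariate mixtures and density estimation. Theorem 2 replaces "sufficiently slowly" in [GRV, MR] by an explicit range that does not depend on the truth.

**Method.** As in [RR, CR], we shift the parameter along a least favourable direction. We first prove that this implicitly defined direction is as smooth as the ratios of the emission densities. Tilting the Dirichlet process produces the direction only approximately, and the error is a potential bias.

The main new step removes this bias. A posterior draw nearly maximises the likelihood among mixtures of *every* finer bandwidth, up to the prior cost of that bandwidth. It therefore nearly solves the score equations at every scale, and we sum these equations over dyadic scales.

## 2. Setting and results

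### Models

Let $(Z_t)$ be a Markov chain on $\{1,\dots,k\}$, with $k$ known and transition matrix $Q$. Given $Z$, the real variables $X_{tc}$, $c\le d$, are independent with densities $f_{Z_tc}$. Write $F_{jc}$ for the law with density $f_{jc}$, and $Fg=\int g\,dF$. We treat two models.

* **(HMM)** $d=1$ and $Q$ is any stochastic matrix.
* **(MIX)** $d\ge3$ and all rows of $Q$ equal the weight vector. This is the model of [GRV].

Let $\vartheta$ denote the free coordinates of $Q$, and let $\eta=(Q,f)$. Let $L(\eta)$ be the likelihood of $X_{1:n}$ with $Z_0$ uniform. The data come from the stationary process with parameter $\eta^*$, which we index by $\mathbb Z$. Its law is $P$.

**Assumption A.** The entries of $Q^*$ are positive, and $Q^*$ is invertible in (HMM). For each $c$, the densities $f^*_{1c},\dots,f^*_{kc}$ are linearly independent. Moreover $f^*_{jc}=r_{jc}\sum_lf^*_{lc}$, where $r_c(x)$ is a probability vector with entries at least $r_{\min}>0$.

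The last condition is the bounded ratio assumption of [GRV]. With $h(f,g)=\|\sqrt f-\sqrt g\|_2$, put
$$\delta(\eta)=\min_{\text{labellings}}\Big(|Q-Q^*|+\sum_{j,c}h(f_{jc},f^*_{jc})\Big).$$
Estimators and posterior draws are labelled so as to attain this minimum, and $\Pi_n$ denotes the relabelled posterior.

The prior on $\vartheta$ is always independent of the emissions, with a continuous positive density on the interior of its range. We may take it to be invariant under relabelling, since symmetrising it does not change $\Pi_n$.

### Efficiency

The tangent space $\mathcal T$ consists of the vectors $a=(a_Q,(a_{jc}))$, where $a_{jc}\in L^2(F^*_{jc})$ is centred and $a_Q$ has zero row sums (and equal rows in (MIX)). Write $\eta^*+a=(Q^*+a_Q,f^*(1+a))$. Define the complete and observed scores
$$s_t(\eta;a)=\frac{a_Q}{Q}(Z_{t-1},Z_t)+\sum_c\big(a_{Z_tc}(X_{tc})-F_{Z_tc}a_{Z_tc}\big),\qquad S_n(\eta;a)=E_\eta\Big[\sum_{t=1}^ns_t(\eta;a)\,\Big|\,X_{1:n}\Big].$$
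These also make sense for uncentred $a$. For bounded $a$, the score $S_n(\eta;a)$ is the derivative at $u=0$ of $\log L$ along the path
$$\Big(Q+ua_Q,\ f\,\frac{1+ua}{1+uFa}\Big).\tag{1}$$

Put $s^a_t=s_t(\eta^*;a)$ and $\Gamma_n(a)=E[\sum_{t=1}^ns_t^a\mid X_{1:n}]$. Give $\mathcal T$ the Hilbert norm $\|a\|^2=E(s_0^a)^2$. The information is given by Louis's missing information formula,
$$I(a,b)=E\,s^a_0s^b_0-\sum_{t\in\mathbb Z}E\operatorname{Cov}(s^a_t,s^b_0\mid X_{\mathbb Z}).\tag{2}$$

We study functionals
$$\psi(\eta)=\Lambda\vartheta+\sum_{j,c}F_{jc}g_{jc}\in\mathbb R^m,$$
where $\Lambda$ is a matrix and the $g_{jc}$ are bounded. Then $\psi(\eta^*+b)=\psi(\eta^*)+\dot\psi(b)$ with $\dot\psi$ linear. We assume that $\dot\psi$ maps $\mathcal T$ onto $\mathbb R^m$.

**Proposition 1.** *Under A, $I(a,a)\ge\kappa\|a\|^2$ for some $\kappa>0$. The unique $a^1,\dots,a^m\in\mathcal T$ with $I(a^i,\cdot)=\dot\psi_i$ have bounded versions. These versions are $\gamma$-Hölder on $\mathbb R$, $\gamma\le1$, if all $r_c$ and $g_{jc}$ are.*

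Define
$$V=\big(I(a^i,a^l)\big)_{i,l},\qquad\hat\psi_n=\psi(\eta^*)+n^{-1}\big(\Gamma_n(a^i)\big)_i .$$
Lemmas 2 and 3 below give local asymptotic normality and $\sqrt n(\hat\psi_n-\psi(\eta^*))\Rightarrow N(0,V)$. By the convolution theorem, $V$ is the efficiency bound and $\hat\psi_n$ is the efficient centring. For $\psi=\vartheta$, the matrix $V$ is the inverse efficient Fisher information.

### Dirichlet process mixtures

Let $\phi_\sigma$ be the $N(0,\sigma^2)$ density. Independently over $(j,c)$, let
$$f_{jc}=\phi_\sigma*G,\qquad G\sim\mathrm{DP}(\alpha G_0),\qquad1/\sigma\sim\text{Gamma},$$
with $G$ and $\sigma$ independent and all hyperparameters fixed. The base law $G_0$ has a density at least $C^{-1}\exp(-C|x|^C)$ for some $C$; a Gaussian will do.

**Assumption B.** For all $j,c$:

1. $f^*_{jc}$ is bounded, and $F^*_{jc}(|x|>u)\le C\exp(-u^\kappa)$ for some $C,\kappa>0$.
2. $\inf_Gh(f^*_{jc},\phi_\sigma*G)=O(\sigma^\beta)$ as $\sigma\to0$, for some $\beta>1/2$.
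3. $r_c$ and $g_{jc}$ are $\gamma$-Hölder on $\mathbb R$, for some $\gamma\in(1/2,1]$.
4. For each $\epsilon>0$ and all large $T$, the Fourier transform satisfies $\sup_{|\xi|\ge T}|\widehat{f^*_{jc}}(\xi)|\ge\exp(-T^\epsilon)$.

By convexity of $h^2$, B2 holds if $h(f^*,f^*(\cdot-u))=O(|u|^\beta)$. It also holds for the $\beta$-Hölder classes of [STG], for every $\beta$. Condition B4 holds whenever the Fourier transform decays only polynomially; its decay need not match $\beta$. Laplace densities with distinct locations satisfy all the conditions on the emissions.

**Theorem 1.** *Under A and B, the following hold in $P$-probability.*

*(a) $\Pi_n\big(\delta(\eta)>n^{-\beta/(2\beta+1)}(\log n)^C\big)\to0$ for some $C$.*

*(b) The posterior law of $\sqrt n(\psi(\eta)-\hat\psi_n)$ converges weakly to $N(0,V)$.*

*(c) For $\psi=\vartheta$, the convergence holds in total variation.*

*Condition B4 can be dropped if the prior is conditioned on all bandwidths being at most $e^{-\sqrt{\log n}}$.*

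Thus equal-tailed credible intervals are asymptotically exact confidence intervals of efficient length. The prior uses neither $\beta$ nor $\gamma$. Taking $k=1$ gives the following.

**Corollary.** *Let $X_1,\dots,X_n$ be i.i.d. with density $f^*$ satisfying B1, B2 and B4. Let $g$ be bounded and Hölder of order greater than $1/2$, with $\operatorname{Var}g(X_1)>0$. Under the DPM posterior, $\sqrt n\big(\int gf-n^{-1}\sum_tg(X_t)\big)$ converges weakly, in probability, to $N(0,\operatorname{Var}g(X_1))$.*

### Histograms

Let $(\mathcal I_M)$ be nested partitions into $M$ bins, with $M$ in an infinite set of integers, that generate the Borel σ-field. As observed in [GRV], the histogram likelihood is proportional to the exact likelihood of the bin labels.

**Theorem 2.** *Assume only A, and take $\psi=\vartheta$. Let $M_n\to\infty$ with $M_n\log n=o(\sqrt n)$. Then every histogram maximum likelihood estimator of $\vartheta$ equals $\hat\psi_n+o_P(n^{-1/2})$. With independent Dirichlet$(\alpha,\dots,\alpha)$ priors on the bin probabilities, $\alpha>0$ fixed, the posterior law of $\sqrt n(\vartheta-\hat\psi_n)$ converges to $N(0,V)$ in total variation, in probability.*

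I do not claim that the thresholds in either theorem are sharp.

## 3. Likelihood calculus

The constants $C$, $\kappa>0$ and $\rho<1$ may change from line to line. Put $q=\frac14\min Q^*$. When $Q\ge q$ entrywise, changing the law of $Z_0$ multiplies the density of $X_{1:n}$ by a factor in $[q,1/q]$. We use this without comment.

Fix a finite partition $\mathcal B$ of $\mathbb R$ such that, for each $c$, the vectors $(F^*_{jc}(B))_{B\in\mathcal B}$ are linearly independent. Any sufficiently fine member of a nested generating sequence works. Indeed, the spaces of linear relations among these vectors decrease and have trivial intersection.

Sections 3–5 hold for any dominating measure. Their constants depend on $\eta^*$ only through $Q^*$, $r_{\min}$ and the numbers $F^*_{jc}(B)$. They may also depend on $\psi$ and on sup-norm bounds for the directions involved. This uniformity is used in Section 7.

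**Lemma 1.** *Let $Q$ have entries in $[q,1]$, and let $e_t\in[0,\infty)^k$ be nonzero. Give each path $z$ a probability proportional to $e_0(z_0)\prod_{t=1}^nQ(z_{t-1},z_t)e_t(z_t)$. For an additive functional $U=\sum_tu_t(z_{t-1},z_t)$, let $|U|_p$ be the $\ell^p$ norm of the sequence $(\max|u_t|)_t$.*

*(a) We have $|\operatorname{Cov}(U,U')|\le C|U|_\infty|U'|_1$. The third joint cumulant satisfies*
$$|\operatorname{cum}(U,U',U'')|\le C|U|_\infty\min\big(|U'|_2|U''|_2,\ |U'|_\infty|U''|_1\big).$$

*(b) If $|U|_\infty\le1$, replacing $(Q,e)$ by another such pair $(\tilde Q,\tilde e)$ changes $EU$ and $\operatorname{Var}U$ by at most*
$$C\Big(n|Q-\tilde Q|+\sum_t1\wedge\max_j\big|\log(\tilde e_t(j)/e_t(j))\big|\Big).$$

*Proof.* The path is Markov, with forward kernels of the form
$$\frac{Q(z,z')\beta_t(z')}{\sum_wQ(z,w)\beta_t(w)}\ge q\,\frac{\beta_t(z')}{\sum_w\beta_t(w)}.$$
The backward kernels satisfy the same kind of bound. Hence the chain forgets geometrically in both directions, uniformly in $e$.

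Covariances of terms at times $s,t$ are therefore $O(\rho^{|s-t|})$. A third cumulant at times $r\le s\le t$ is a covariance across the larger gap, so it is $O(\rho^{(t-r)/2})$. Summing gives (a).

For changes of $Q$ and bounded changes of $\log e_t$, part (b) follows from (a) by differentiating along the log-linear interpolation.

Make the remaining changes one at a time. Changing $e_t$ alters the law of $z_t$, but not the law of the path given $z_t=j$. In that conditional law, $j$ enters only through the factors $Q(z_{t-1},j)$ and $Q(j,z_{t+1})$, which lie in $[q,1]$. It enters $U$ through two terms. By the bounded case and (a), $E[U\mid z_t=j]$ and $\operatorname{Var}(U\mid z_t=j)$ vary by $O(1)$ with $j$. The formulas for total mean and total variance finish the proof. ∎

We apply Lemma 1 to the law of $Z$ given $X$, for which $e_t(j)=\prod_cf_{jc}(X_{tc})$. In particular, $S_n(\eta^*;a)=\Gamma_n(a)+O(1)$ for bounded $a$.

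We also use Bernstein's inequality for Markov chains [P, Section 3]. For a stationary uniformly ergodic chain with mixing time at most $\tau$, and $|g|\le1$, it bounds the probability that a sum of $n$ terms deviates from its mean by $u$ by
$$2\exp\Big(-\frac{\kappa u^2}{\tau\{(n+\tau)\operatorname{Var}g+u\}}\Big).$$
When $Q\ge q$, the windows of length $\ell$ of $(Z_t,X_t)$ form a chain with mixing time at most $C\ell$. So if $g$ depends on such a window and $g_t$ are its shifts, then
$$\Pr\Big(\Big|\sum_{t=1}^n(g_t-Eg)\Big|>C\ell\big(\sqrt{nx\,Eg^2}+x\big)\Big)\le2e^{-x}.\tag{3}$$

Write $|b|(x)=|b_Q|+\sum_{j,c}|b_{jc}(x_c)|$. The ratio bound in A gives $E|b|(X_0)^2\le C\|b\|^2$. For bounded $a,b\in\mathcal T$, put
$$J_n(a,b)=-\frac d{du}S_n(\eta^*+ub;a)\Big|_{u=0}.$$

**Lemma 2.** *The form $I$ is continuous and symmetric, and $0\le I(a,a)\le\|a\|^2$. For bounded $a,b\in\mathcal T$:*

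*(a) $E\,\Gamma_n(a)\Gamma_n(b)=nI(a,b)+O(1)$, and $n^{-1/2}\Gamma_n(a)\Rightarrow N(0,I(a,a))$.*

*(b) $P\big(|J_n(a,b)-nI(a,b)|>C(\sqrt{nx}\,\|b\|+x)\big)\le Ce^{-x}$ for $x\ge1$.*

*Proof.* The covariance in (2) is at most $C\rho^{|t|}|a|(X_t)|b|(X_0)$ in absolute value, which gives continuity. Stationarity gives symmetry. The $s^a_t$ are martingale differences, so
$$E\,\Gamma_n(a)\Gamma_n(b)=nE\,s_0^as_0^b-E\operatorname{Cov}\Big(\sum_ts^a_t,\sum_ts^b_t\,\Big|\,X_{1:n}\Big).$$
By forgetting, this is $nI(a,b)+O(1)$. The bounds on $I(a,a)$ follow, since bounded vectors are dense.

Also $\Gamma_n(a)=\sum_{t=1}^nE[s^a_t\mid X_{\mathbb Z}]+O(1)$. These summands are bounded and stationary. They are geometrically well approximated by functions of finite windows of a geometrically uniformly mixing sequence. The central limit theorem [B, Theorem 21.1] therefore applies.

For (b), differentiation and forgetting give $J_n(a,b)=\sum_{t=1}^n\xi_t+O(1)$, where the $\xi_t$ are the shifts of
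$$\xi_0=E\Big[\frac{a_Qb_Q}{Q^{*2}}(Z_{-1},Z_0)+\sum_cF^*_{Z_0c}(a_{Z_0c}b_{Z_0c})\,\Big|\,X_{\mathbb Z}\Big]-\sum_t\operatorname{Cov}(s^a_t,s^b_0\mid X_{\mathbb Z}).$$
Here $E\xi_0=I(a,b)$. Let $\xi^{(\ell)}$ be the same expression computed on the window $[-\ell,\ell]$, and put $\xi^{(-1)}=0$. Treating $|t|\le\ell/2$ and $|t|>\ell/2$ separately gives
$$|\xi^{(\ell)}-\xi^{(\ell-1)}|\le C\rho^\ell\big(|b|(X_0)+\|b\|\big).$$
Apply (3) to the $\ell$-th difference, with $x+\ell$ in place of $x$, and sum over $\ell$. ∎

**Lemma 3.** *Let $a$ range over a bounded subset of the span of finitely many bounded tangent vectors. Let $Q\ge2q$ and $L(\eta)>0$. Let $\bar a=(a_Q,(\bar a_{jc}))$ with $\|\bar a_{jc}\|_\infty\le C$, and let $\eta'$ be the point (1) with direction $\bar a$ and $u=n^{-1/2}$. Put*
$$\omega=|Q-Q^*|+\sum_{j,c}|F_{jc}\bar a_{jc}|+\frac1n\sum_{t,j,c}\Big(|\bar a_{jc}-a_{jc}|+1\wedge\Big|\frac{f_{jc}}{f^*_{jc}}-1\Big|\Big)(X_{tc}).$$
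*Then, uniformly in $a$, $\bar a$ and $\eta$,*
$$\log\frac{L(\eta')}{L(\eta)}=\frac{S_n(\eta;\bar a)}{\sqrt n}-\frac12I(a,a)+O(\omega)+o_P(1).$$

*Proof.* The likelihood ratio is $E_\eta[e^U\mid X_{1:n}]$, where $U$ is the complete-data log-likelihood ratio. Since $|U|_\infty\le Cn^{-1/2}$, Lemma 1(a) applied to the tilted chains shows that its logarithm is $EU+\frac12\operatorname{Var}U+O(n^{-1/2})$. Expanding the logarithms in $U$ turns this into
$$\frac{S_n(\eta;\bar a)}{\sqrt n}+\frac1{2n}\Big\{\operatorname{Var}_\eta\Big(\sum_ts_t(\eta;\bar a)\,\Big|\,X_{1:n}\Big)-\sum_tE_\eta\Big[\frac{a_Q^2}{Q^2}(Z_{t-1},Z_t)+\sum_c\bar a^2_{Z_tc}(X_{tc})\,\Big|\,X_{1:n}\Big]\Big\},$$
up to $O(\omega+n^{-1/2})$.

By Lemma 1, replacing $(\eta,\bar a)$ by $(\eta^*,a)$ changes the expression in braces by $O(n\omega)$. It then equals $-J_n(a,a)-S_n(\eta^*;(0,(a_{jc}^2)))$, which is $-nI(a,a)+O_P(\sqrt n)$ by Lemma 2. Uniformity in $a$ follows by expanding these quadratic forms in the finitely many generators. ∎

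## 4. Identifiability and least favourable directions

**Lemma 4.** *For every $\eta$, $E\,(L(\eta)/L(\eta^*))^{1/2}\le Ce^{-\kappa n\delta(\eta)^2}$.*

*Proof.* Let $\tau=(Q,(F_{jc}(B)))$ be the parameter of the data coarsened by $\mathcal B$. It ranges over a compact set.

We use the three-view structure of [AMR]. Given $Z_2$, the variable $X_{2c}$ and two further views are independent. The further views are $X_1,X_3$ in (HMM), and two other coordinates of $X_2$ in (MIX). Under a stationary law $\pi$, the three coarsened views have law
$$\sum_j\pi_j\,y^1_j\otimes y^2_j\otimes y^3_j,\tag{4}$$
where the $y^i_j$ are probability vectors. In (HMM) they are the rows of $F$, $\tilde QF$ and $QF$, with $\tilde Q$ the reversed kernel. At $\tau^*$, each of the three families is linearly independent. By Kruskal's theorem [K], the decomposition into at most $k$ terms is then unique up to order. So (4) identifies $\tau^*$ up to labelling.

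*Local inversion.* Suppose a directional derivative of (4) vanishes at $\tau^*$. Contract two slots with the vectors dual to $y^2_j$ and $y^3_j$. This shows that $\dot y^1_j$ is a multiple of $y^1_j$. Its entries sum to zero, so $\dot y^1_j=0$. Likewise $\dot y^2_j=\dot y^3_j=0$, and then $\dot\pi=0$. Doing this for each $c$ gives $\dot\tau=0$.

Hence, on a neighbourhood $\mathcal U$ of $\tau^*$ on which $Q\ge q$,
$$|\tau-\tau^*|\le C\,h(p_\eta,p_{\eta^*}),$$
where $p_\eta$ is the stationary density of $X_{1:3}$.

Let $p(x,B)=\sum_j\pi_jy^3_j(B)f_{jc}(x)$ be the joint density of $X_{2c}$ and the coarsened third view. For $\mathcal U$ small, $f_{jc}(x)=\sum_Bu_j(B)p(x,B)$, with coefficients $u_j$ that are Lipschitz in $\tau$. Put $\Delta(x)^2=\sum_B(\sqrt p-\sqrt{p^*})^2(x,B)$. The ratio bound gives $p^*(x,B)\le Cf^*_{jc}(x)$. Dropping indices, we obtain
$$|f-f^*|\le C\big(\sqrt{f^*}\Delta+\Delta^2+|\tau-\tau^*|f^*\big).$$
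Use $(\sqrt f-\sqrt{f^*})^2\le(f-f^*)^2/f^*$ where $\Delta^2<f^*$, and $(\sqrt f-\sqrt{f^*})^2\le|f-f^*|$ elsewhere. In both cases the result is at most $C(\Delta^2+|\tau-\tau^*|^2f^*)$. Integrating gives
$$\delta(\eta)\le C\,h(p_\eta,p_{\eta^*})\qquad(\tau\in\mathcal U).$$
An $L^1$ analogue of this inequality appears in [MR].

*Near alternatives.* Let $\tau\in\mathcal U$ and write $h=h(p_\eta,p_{\eta^*})$. As in [BB], take
$$g=\frac{\sqrt{p_\eta}-\sqrt{p_{\eta^*}}}{\sqrt{p_\eta}+\sqrt{p_{\eta^*}}}.$$
Then $|g|\le1$, its means under the two laws differ by $h^2$, and both second moments are at most $h^2$. By (3), thresholding $\sum_tg(X_{t:t+2})$ gives a test with both errors at most $Ce^{-\kappa nh^2}$. The Hellinger affinity is at most the sum of the square roots of the two errors. This proves the lemma on $\mathcal U$ and its relabellings.

*Far alternatives.* Let $\tau$ lie outside all relabellings of $\mathcal U$. Let $A_\ell(\tau)$ be the affinity between $\ell$ coarsened observations under $\tau$ and under $\tau^*$, summed over all pairs of initial states.

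Under $\tau$, the empirical triple frequencies converge almost surely to the triple law of some stationary version of $\tau$. By identifiability, this differs from the true triple law. So the laws of the infinite sequences are mutually singular, and $A_\ell(\tau)\to0$.

For consecutive blocks $x,x'$ and initial state $z$, we have $P_z(x,x')\le P_z(x)\sum_wP_w(x')$. Hence $A_{\ell+\ell'}\le A_\ell A_{\ell'}$. Each $A_\ell$ is continuous and at most $k^2$, so compactness gives $A_n\le Ce^{-\kappa n}$ uniformly. Coarsening only increases affinity and $\delta$ is bounded, so the lemma follows. ∎

**Proof of Proposition 1.** Let $a\in\mathcal T$ be bounded. By Lemmas 2 and 3,
$$\log\frac{L(\eta^*+a/\sqrt n)}{L(\eta^*)}\Rightarrow N\big(-\tfrac12I(a,a),\,I(a,a)\big).$$
Fatou's lemma and Lemma 4 give $e^{-I(a,a)/8}\le Ce^{-\kappa\|a\|^2}$. Replacing $a$ by large multiples gives $I(a,a)\ge8\kappa\|a\|^2$, and this extends to $\mathcal T$ by density. The Riesz theorem now provides the $a^i$, with $\|a^i\|\le C$.

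For regularity, fix $a=a^i$ and $c$. Write $x=X_{0c}$, and let $Y$ consist of all the other observations. Put $w_l=P(Z_0=l\mid Y)$ and $r=r_c(x)$, so that
$$\zeta_l:=P(Z_0=l\mid X_{\mathbb Z})=\frac{r_lw_l}{r\cdot w}.$$
Let $s'_t$ equal $s^a_t$, except that the term $a_{Z_0c}(x)$ is deleted at $t=0$. Define
$$D_l=\sum_t\big(E[s'_t\mid Y,Z_0=l]-E[s'_t\mid Y,Z_0=1]\big).$$
Forgetting gives $E|D_l|\le C\|a\|$. Given $Z_0$, the variable $x$ is independent of $(Z,Y)$. Therefore
$$\sum_t\operatorname{Cov}(s^a_t,1_{Z_0=j}\mid X_{\mathbb Z})=\zeta_j\Big(a_{jc}(x)+D_j-\sum_l\zeta_l(a_{lc}(x)+D_l)\Big).$$

Let $b\in\mathcal T$ be bounded, with $b_{jc}$ its only nonzero component. Since $b_{jc}$ is centred, $E\,s^a_0s^b_0=E[\zeta_ja_{jc}(x)b_{jc}(x)]$ and $E[\zeta_jD_jb_{jc}(x)]=0$. Substitute in (2) and condition on $Z_0=j$. This gives
$$I(a,b)=\int b_{jc}\,\big(H(r_c)a_c+R(r_c)\big)_j\,dF^*_{jc},$$
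where $a_c=(a_{lc})_l$ and
$$H(r)=E\Big[\frac{ww^{\top}}{r\cdot w}\Big]\operatorname{diag}(r),\qquad R(r)=E\Big[w\,\frac{\sum_lr_lw_lD_l}{r\cdot w}\Big].$$

Both $H$ and $R$ are bounded and Lipschitz on the probability vectors with entries at least $r_{\min}$. Also $E[ww^\top/(r\cdot w)]\ge E\,ww^\top$. By Jensen's inequality, the last matrix dominates its analogue with $Y$ replaced by the coarsened third view. That analogue is positive definite, because $(\pi_jy^3_j(B))$ has rank $k$. Hence $H^{-1}$ is bounded and Lipschitz too.

Let $g_c$ be the vector of $i$-th components of $g_{1c},\dots,g_{kc}$. The equations $I(a,b)=\dot\psi_i(b)$ yield, almost everywhere under each $F^*_{jc}$,
$$a_c(x)=H(r_c(x))^{-1}\big(g_c(x)-R(r_c(x))+v_c\big)$$
for a constant vector $v_c$. Integrating the equations shows that $|v_c|\le C$. The right side is the required version. ∎

## 5. Two general steps

Let $\log n\le K_n=o(\sqrt n)$. We say that a set $\mathcal F_n$ of densities has *complexity $K_n$* if there are sets $\Omega_c$, with $F^*_{jc}(\Omega_c)\ge1-n^{-2}$ for all $j,c$, and a partition of $\mathcal F_n$ into at most $e^{K_n}$ classes, such that
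$$|f-f'|\le n^{-2}f^*_{jc}\quad\text{on }\Omega_c,\text{ for all }j,c,$$
whenever $f$ and $f'$ lie in the same class. Let $\Theta_n$ be the set of $\eta$ with all $f_{jc}\in\mathcal F_n$.

**Lemma 5.** *Suppose $\mathcal F_n$ has complexity $K_n$. There is $C_0$ such that, with probability tending to one, the following hold for all $\eta\in\Theta_n$.*

*(a) If $n\delta(\eta)^2>C_0K_n$, then $L(\eta)\le e^{-2K_n}L(\eta^*)$.*

*(b) If $n\delta(\eta)^2\le C_0K_n$ and $L(\eta)>0$, then*
$$\sum_{t,j,c}1\wedge\big|f_{jc}/f^*_{jc}-1\big|^2(X_{tc})\le CK_n,\tag{5}$$
$$\big|S_n(\eta;a^i)+n(\psi(\eta)-\hat\psi_n)_i\big|\le CK_n.\tag{6}$$

*Proof.* Write $K=K_n$. With probability tending to one, every $X_{tc}$ lies in $\Omega_c$. Split $\Theta_n$ into $e^{CK}$ cells, within which each density stays in one class and each entry of $Q$ varies by at most $n^{-2}$. Choose $(Q^\circ,f^\circ)$ in each cell, and define $\eta^+$ by
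$$Q^+_{jl}=\frac{Q^\circ_{jl}+n^{-2}}{1+kn^{-2}},\qquad f^+=\frac{f^\circ+n^{-2}f^*}{1+n^{-2}}.$$

For $\eta$ in the cell and $n$ large, $L(\eta)\le2L(\eta^+)$ and $\int_{\Omega_c}|f-f^+|\le Cn^{-2}$. In particular, the masses of $f$ and $f^+$ outside $\Omega_c$ differ by $O(n^{-2})$. Any density $f$ has mass at most $2h^2(f,f^*)+2n^{-2}$ outside $\Omega_c$. It follows that $h^2(f,f^*)\le Ch^2(f^+,f^*)+Cn^{-2}$, and conversely, under every labelling.

Part (a) now follows from Markov's inequality, Lemma 4 at the points $\eta^+$, and a union bound.

For (b), consider a cell with $n\delta(\eta^+)^2\le CK$. Put $v=f^+/f^*-1$ and $A_{jc}=\{f^*_{jc}>0,\ |v_{jc}|\le1/4\}$. Outside $A_{jc}$ we have $f^++f^*\le C(\sqrt{f^+}-\sqrt{f^*})^2$. So its complement has mass $O(K/n)$ under both densities. Define $b\in\mathcal T$ by
$$b_Q=Q^+-Q^*,\qquad b_{jc}=v_{jc}1_{A_{jc}}-F^*_{jc}(v_{jc}1_{A_{jc}}).$$
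The subtracted constant is $O(K/n)$. Hence $|b_{jc}|\le1/2$ and $\|b\|^2\le CK/n$, and $\|f-f^*(1+b)\|_1\le CK/n$ throughout the cell. Consequently
$$\psi_i(\eta)-\psi_i(\eta^*)=I(a^i,b)+O(K/n).\tag{7}$$

Apply (3) and Lemma 2(b) with $x$ a large multiple of $K$. With probability tending to one, for all these cells simultaneously,
$$\sum_{t,j,c}1\{X_{tc}\notin A_{jc}\}+\sum_t|b|(X_t)^2+|J_n(a^i,b)-nI(a^i,b)|\le CK.\tag{8}$$

On $A_{jc}\cap\Omega_c$ we have $f=f^*(1+b)(1+O(K/n))$. Together with (8), this proves (5). By Lemma 1(b), it also gives
$$S_n(\eta;a^i)=S_n(\eta^*+b;a^i)+O(K).$$

Finally consider $u\mapsto S_n(\eta^*+ub;a^i)$ on $[0,1]$. Let $U$ be the sum of the complete scores and $\mathcal L$ the complete-data log-likelihood, both as functions of $u$. The second derivative of this map is
$$E\ddot U+2\operatorname{Cov}(\dot U,\dot{\mathcal L})+\operatorname{Cov}(U,\ddot{\mathcal L})+\operatorname{cum}(U,\dot{\mathcal L},\dot{\mathcal L}),$$
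where all moments are conditional on the data. The $t$-th terms of $\dot U,\ddot U,\dot{\mathcal L},\ddot{\mathcal L}$ are bounded by constant multiples of $\|b\|$, $\|b\|^2$, $|b|(X_t)$ and $|b|(X_t)^2$ respectively. By Lemma 1(a) and (8), the second derivative is $O(K)$. Therefore
$$S_n(\eta^*+b;a^i)=\Gamma_n(a^i)-J_n(a^i,b)+O(K),$$
and (6) follows from (7) and (8). ∎

Put $W(\eta)=\sqrt n(\psi(\eta)-\hat\psi_n)$.

**Lemma 6.** *Suppose there are sets $\mathcal G_n$ with $\Pi_n(\mathcal G_n)\to1$ in probability, and maps $T_y$, $y\in\mathbb R^m$, with the following properties. Uniformly for bounded $y$,*
$$W(T_y\eta)=W(\eta)+Vy+o_P(1)\quad\text{uniformly on }\mathcal G_n,\tag{9}$$
*and, uniformly over measurable $\Phi\ge0$,*
$$\int\Phi\,d\Pi_n\ge(1-o_P(1))\int_{\mathcal G_n}\Phi(T_y\eta)\,e^{-y\cdot W-y^\top Vy/2}\,d\Pi_n.\tag{10}$$
*Then the law of $W$ under $\Pi_n$ converges weakly to $N(0,V)$, in probability. If (9) has no error term, the convergence holds in total variation.*

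*Proof.* Passing to subsequences, we may assume that the errors tend to zero almost surely. Taking $\Phi=1$ and $y$ a signed coordinate vector shows that $W$ is tight.

Let $\varphi$ be the $N(0,V)$ density and put $s=Vy$. The exponential in (10) equals $\varphi(W+s)/\varphi(W)$. Let $0\le g\le1$ be continuous and supported in the ball of radius $R$. With $\Phi=g(W)\varphi(W-s)$ we get, uniformly for $|s|\le2R$,
$$\int g(W)\varphi(W-s)\,d\Pi_n\ge\int_{\mathcal G_n\cap\{|W|\le R\}}g(W+s)\varphi(W+s)\,d\Pi_n-o(1).$$
Integrating over $|s|\le2R$ gives
$$\int g(W)\,d\Pi_n\ge\Pi_n\big(\mathcal G_n\cap\{|W|\le R\}\big)\int g\varphi-o(1).$$
Letting $R\to\infty$ and using the portmanteau theorem gives weak convergence. If (9) is exact, the same inequality holds uniformly over Borel functions $0\le g\le1$ supported in the ball. This gives convergence in total variation. ∎

To verify (10) we use the multiplicative quasi-invariance of the Dirichlet process [TVY; FX, Section 2.2]. If $w$ is bounded away from $0$ and $\infty$, the image of $\mathrm{DP}(\alpha G_0)$ under $G\mapsto wG/G(w)$ has density
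$$\exp\Big(-\alpha\int\log w\,dG_0\Big)\,G(1/w)^{-\alpha}\tag{11}$$
with respect to $\mathrm{DP}(\alpha G_0)$. When $\|w-1\|_\infty=O(n^{-1/2})$, this density is uniformly $\exp(O(\alpha/\sqrt n))$.

## 6. Proof of Theorem 1

The letter $\lambda$ denotes a power of $\log n$ that may change from line to line. By B1, we can choose such a power $x_n\ge\log n$ with $F^*_{jc}(|x|>x_n)\le n^{-3}$. Put
$$\Omega_c=\{x:\ |x|\le x_n,\ \min_jf^*_{jc}(x)\ge n^{-3}\}.$$
By the ratio bound, $F^*_{jc}(\Omega_c)\ge1-n^{-2}$ for large $n$. We work on the event that every $X_{tc}$ lies in $\Omega_c$.

**Lemma 7.** *For large $n$, uniformly over $s\in[n^{-2},1]$ and all probability measures $G$:*

*(a) The prior gives mass at least $e^{-\lambda/s}$ to the event that $f\ge(1-2/n)\,\phi_s*G+n^{-2}$ on $[-x_n,x_n]$. For the conditioned prior, this holds when $s\le e^{-\sqrt{\log n}}$.*

*(b) The Gaussian mixtures of bandwidth at least $s$ split into at most $e^{\lambda/s}$ classes of sup-norm diameter at most $n^{-6}$ on $[-x_n,x_n]$.*

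*Proof.* We discretise by moment matching, as in [GV, Chapter 9]. Move the mass of $G$ outside $[-2x_n,2x_n]$ to an endpoint, and split this interval into $O(x_n/s)$ pieces of length at most $s$. Let $\ell=\lceil\log n\rceil$. On each piece, Carathéodory's theorem replaces $G$ by at most $\ell$ atoms with the same moments of orders $0,\dots,\ell-1$.

Since $\|\phi_1^{(\ell)}\|_\infty\le\sqrt{\ell!}$, Taylor's formula shows that $\phi_s*G$ changes on $[-x_n,x_n]$ by at most
$$Cs^{-1}\big(e^{-x_n^2/2}+(\ell!)^{-1/2}\big)\le n^{-8}.$$
The new measure has at most $\lambda/s$ atoms. Rounding its atoms and weights to multiples of $n^{-20}$ proves (b), because a mixture of bandwidth at least $s$ is also a mixture of bandwidth $s$.

For (a), mix the discrete measure with the uniform law on a grid of spacing $s$ covering $[-x_n,x_n]$, giving the grid weight $1/n$. The result has $N\le\lambda/s$ atoms, with weights $p_i$. Its convolution with $\phi_s$ is at least $(1-1/n)\phi_s*G+\kappa/(nx_n)$ on $[-x_n,x_n]$. So the event in (a) occurs if:

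* the bandwidth lies in $[s-n^{-12},s]$;
* the first $N$ stick-breaking atoms lie within $n^{-12}$ of the prescribed atoms;
* their weights lie in $(1-1/n)p_i+[0,1/(2nN)]$.

These three events are independent. The first two have probability at least $e^{-\lambda/s}$. The first $N$ weights have joint density at least $\alpha^NR^{\alpha-1}$, where $R$ is the remaining mass, and $R\in[1/(2n),1/n]$ on the third event. So that event also has probability at least $e^{-\lambda/s}$. Conditioning only increases the prior density of the permitted bandwidths. ∎

### Step 1: contraction

Put $\sigma_*=n^{-1/(2\beta+1)}$. For each emission, choose $G_*$ by B2 and let
$$f^\flat=(1-n^{-3})\,\phi_{\sigma_*}*G_*+n^{-3}f^*.$$
The inequality $\mathrm{KL}(f,g)\le Ch^2(f,g)(1+\log\|f/g\|_\infty)$ [GV, Appendix B] gives $\mathrm{KL}(f^*,f^\flat)\le\lambda\sigma_*^{2\beta}$.

The divergence between the observed laws at $\eta^*$ and at $(Q^*,f^\flat)$ is at most the complete-data divergence. This is at most $\lambda n\sigma_*^{2\beta}=\lambda/\sigma_*$. Hence
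$$E\log_+\frac{L(\eta^*)}{L(Q^*,f^\flat)}\le\lambda/\sigma_*.$$

Since $f^*$ is bounded, the event in Lemma 7(a) for $(\sigma_*,G_*)$ implies $f\ge(1-2/n)f^\flat$ on $[-x_n,x_n]$. The event $Q\ge(1-1/n)Q^*$ has prior mass at least $n^{-C}$. By Markov's inequality, there is a fixed power $\lambda_1$ of $\log n$ such that, with probability tending to one,
$$\int L\,d\Pi\ge e^{-\lambda_1/\sigma_*}L(\eta^*).\tag{12}$$

Let $\sigma_n=\sigma_*/(\lambda_1\log n)$. Under either version of the prior, the probability that some bandwidth is below $\sigma_n$ is at most $Ce^{-\kappa/\sigma_n}$. By (12) and Fubini's theorem, its posterior probability tends to zero.

By Lemma 7(b), the mixtures of bandwidth at least $\sigma_n$ have complexity $K_n=\lambda/\sigma_*$, and we may take $K_n\ge\lambda_1/\sigma_*$. Since $\beta>1/2$, we have $K_n=o(\sqrt n)$. Lemma 5(a) and (12) now give $\Pi_n(n\delta^2>C_0K_n)\to0$. This proves part (a).

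### Step 2: the bandwidths are small

Fix $B>0$. Suppose that $f=\phi_\sigma*G$ satisfies $\|f-f^*\|_1\le n^{-1/4}$ and $\sigma>(\log n)^{-B}$. With $T=(\log n)^{B+1}$,
$$\sup_{|\xi|\ge T}|\widehat{f^*}(\xi)|\le n^{-1/4}+e^{-\sigma^2T^2/2}\le2\exp\big(-T^{1/(B+1)}/4\big).$$
This contradicts B4 for large $n$. Hence, for every fixed $B$, with posterior probability tending to one, all bandwidths satisfy
$$\sigma_n\le\sigma\le(\log n)^{-B}.\tag{13}$$
For the conditioned prior the upper bound is automatic. This is the only use of B4.

### Step 3: posterior draws nearly maximise the likelihood

Fix $(j,c)$, and let $\eta[f']$ denote $\eta$ with $f_{jc}$ replaced by $f'$. Integrating first over $f_{jc}$ shows that the event
$$L(\eta)<n^{-1}\int L(\eta[f'])\,d\Pi(f')$$
has posterior probability at most $1/n$. Off this event, Lemma 7(a) gives
$$\log\frac{L(\eta[\phi_s*G'])}{L(\eta)}\le\frac\lambda s\qquad\text{for all }G'\text{ and all }s\in[n^{-2},\sigma],\tag{14}$$
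where $\sigma$ is the bandwidth of $f_{jc}$.

Let $\mathcal G_n$ be the set on which $n\delta^2\le C_0K_n$ and (13) and (14) hold for all $(j,c)$. The constant $B$ is chosen below. Then $\Pi_n(\mathcal G_n)\to1$. From now on we also work on the event of Lemma 5.

Take $\eta\in\mathcal G_n$ and write $f=f_{jc}=\phi_\sigma*G$. Regard a function $b$ as a direction in component $(j,c)$ only. Suppose $u>0$ and $\|ub\|_\infty\le1/2$, and suppose both $f(1\pm ub)$ are multiples of Gaussian mixtures of bandwidth $s\in[n^{-2},\sigma]$.

Apply Jensen's inequality to the conditional expectation of the complete-data likelihood ratio, and use $z-z^2\le\log(1+z)\le z$ for $|z|\le1/2$. This gives
$$\log\frac{L\big(\eta[f(1\pm ub)/(1\pm uFb)]\big)}{L(\eta)}\ge\pm uS_n(\eta;b)-u^2\sum_tb(X_{tc})^2.$$
Combining this with (14) yields the approximate score equation
$$|S_n(\eta;b)|\le\frac\lambda{su}+u\sum_tb(X_{tc})^2.\tag{15}$$

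### Step 4: removing the bias

Let $a$ be a bounded $\gamma$-Hölder function. Tilting $G$ in direction $a$ moves $f$ in the direction
$$\bar a(x)=\frac{\int a(\mu)\phi_\sigma(x-\mu)\,dG(\mu)}{f(x)}.$$
We claim that, uniformly on $\mathcal G_n$,
$$S_n(\eta;a-\bar a)=o(\sqrt n).\tag{16}$$

First we bound $\bar a-a$. The Hölder condition gives $F|\bar a-a|\le C\sigma^\gamma$. By (5), $f(X_{tc})\ge n^{-3}/2$ for all but $CK_n$ times $t$. At such points, the part of the integral with $|\mu-X_{tc}|>\sigma\log n$ has relative weight at most $n^{-2}$. Thus
$$|\bar a-a|(X_{tc})\le C(\sigma\log n)^\gamma\quad\text{for all but }CK_n\text{ times }t.\tag{17}$$

Let $s_l=2^{-l}\sigma$, and let $l_*$ be the first index with $s_l\le1/n$. Decompose
$$a-\bar a=b_0+\sum_{l=1}^{l_*}b_l+(a-\phi_{s_{l_*}}*a),$$
where
$$b_0=\phi_\sigma*a-\bar a,\qquad b_l=\phi_{s_l}*a-\phi_{s_{l-1}}*a.$$
To apply (15) to these pieces, we use one identity: as a function of $x$, the product $\phi_\sigma(x-\mu)\phi_s(x-z)$ is a positive multiple of a Gaussian density of bandwidth $(\sigma^{-2}+s^{-2})^{-1/2}$. For $s\le\sigma$, this bandwidth lies in $[s/\sqrt2,s]$.

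*The first piece.* We have
$$f(x)\big(1\pm ub_0(x)\big)=\iint\phi_\sigma(x-\mu)\phi_\sigma(x-z)\big(1\pm u(a(z)-a(\mu))\big)\,dz\,dG(\mu).$$
For $u$ below a constant $\kappa$, the last factor is at least $1/2$. So (15) applies with $s=\sigma/\sqrt2$. By (17),
$$\sum_tb_0(X_{tc})^2\le R:=\lambda n\sigma^{2\gamma}+CK_n.$$
Choose $u=\min(\kappa,(\sigma R)^{-1/2})$. Since $1/\sigma$ and $K_n$ are both at most $\lambda/\sigma_*$,
$$|S_n(\eta;b_0)|\le\lambda\big(\sigma^{-1}+\sqrt{R/\sigma}\big)\le\lambda\big(n^{1/(2\beta+1)}+\sqrt n\,\sigma^{\gamma-1/2}\big).$$

*The intermediate pieces.* We have $b_l=\phi_{s_l}*\tilde b_l$, where $\tilde b_l=a-\phi_{\sqrt3s_l}*a$ satisfies $\|\tilde b_l\|_\infty\le Cs_l^\gamma$. Choose
$$u=\kappa s_l^{-\gamma}(ns_l)^{-1/2}.$$
Since $ns_l\ge1/2$, we have $\|u\tilde b_l\|_\infty\le1/2$ for small $\kappa$. Then
$$f\,(1\pm ub_l)=(\phi_\sigma*G)\cdot\big(\phi_{s_l}*(1\pm u\tilde b_l)\big)$$
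is a multiple of a Gaussian mixture with bandwidth in $[s_l/\sqrt2,s_l]$. By (15),
$$|S_n(\eta;b_l)|\le\frac\lambda{s_lu}+Cuns_l^{2\gamma}\le\lambda\sqrt n\,s_l^{\gamma-1/2}.$$
Because $\gamma>1/2$, these bounds sum geometrically.

*The last piece* has sup-norm $O(n^{-\gamma})$, so its score is $O(n^{1-\gamma})$.

Altogether,
$$n^{-1/2}|S_n(\eta;a-\bar a)|\le\lambda\big(\sigma^{\gamma-1/2}+n^{1/(2\beta+1)-1/2}\big)+Cn^{1/2-\gamma}.$$
The power $\lambda$ does not depend on $B$. Taking $B$ large in (13) proves (16).

### Step 5: the shift

For $y\in\mathbb R^m$, let $a=\sum_iy_ia^i$. By Proposition 1 and B3, its components are bounded and $\gamma$-Hölder. Define $T_y$ by keeping the bandwidths fixed and mapping
$$Q\mapsto Q+\frac{a_Q}{\sqrt n},\qquad G_{jc}\mapsto\frac{(1+a_{jc}/\sqrt n)\,G_{jc}}{1+G_{jc}a_{jc}/\sqrt n}.$$
This map is injective. It sends $\eta$ to the point (1) with direction $\bar a$ and $u=n^{-1/2}$.

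On $\mathcal G_n$ we have $F|\bar a-a|\to0$ and $\|f-f^*\|_1\to0$ uniformly. Therefore
$$\sqrt n\big(\psi(T_y\eta)-\psi(\eta)\big)=\dot\psi(a)+o(1)=Vy+o(1).$$
This is (9), and it has no error term when $\psi=\vartheta$.

The same two bounds, together with (5) and (17), show that the quantity $\omega$ of Lemma 3 tends to zero uniformly on $\mathcal G_n$. Lemma 3, (16) and (6) then give
$$\log\frac{L(T_y\eta)}{L(\eta)}=-y\cdot W(\eta)-\tfrac12y^\top Vy+o_P(1),$$
uniformly on $\mathcal G_n$ and for bounded $y$.

By (11) and the continuity of the prior density of $\vartheta$, the map $T_y$ changes the prior on $\mathcal G_n$ by a factor $1+o(1)$. Both $\mathcal G_n$ and its image lie in a small neighbourhood of $\eta^*$, on which $\Pi_n$ is proportional to $L\,d\Pi$. Changing variables gives (10). Lemma 6 now proves (b) and (c). ∎

## 7. Proof of Theorem 2

The bin labels follow a well-specified model of the same type, with the same $Q^*$ and the same lower bound $r_{\min}$. Take $\mathcal B$ to be a fixed member of $(\mathcal I_M)$. Then all constants in Sections 3–5 are uniform over finer partitions. In particular, the least favourable directions of the binned models are uniformly bounded. Write $I_M$, $\Gamma^M_n$, $V_M$ and $\hat\psi^M_n$ for the binned quantities.

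**Comparison with the full model.** For bounded $b\in\mathcal T$, let $b^M$ be obtained by averaging each $b_{jc}$ over the bins under $F^*_{jc}$. Then
$$\Gamma^M_n(b^M)=E[\Gamma_n(b)\mid\text{bin labels}].$$
By Lemma 2(a), the form $\mathcal D_M(b,b')=I(b,b')-I_M(b^M,b'^M)$ satisfies, uniformly in $M$,
$$\mathcal D_M(b,b)=n^{-1}E\big(\Gamma_n(b)-\Gamma^M_n(b^M)\big)^2+O(1/n).$$
Thus $0\le\mathcal D_M(b,b)\le\|b\|^2$. Let first $M\to\infty$, using martingale convergence, and then $n\to\infty$. This shows that $\mathcal D_M(b,b)\to0$ for each fixed $b$.

Fix a coordinate $\vartheta_i$. Let $a$ and $\tilde a$ be its least favourable directions in the full and binned models, with efficiency bounds $v$ and $v_M$. The step function $\tilde a$ also belongs to $\mathcal T$. Since $\dot\psi_i(b)$ depends only on $b_Q$,
$$I(a,\tilde a)=\dot\psi_i(\tilde a)=v_M,\qquad I_M(\tilde a,a^M)=\dot\psi_i(a)=v.$$
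By the Cauchy–Schwarz inequality,
$$|v_M-v|=|\mathcal D_M(a,\tilde a)|\le C\,\mathcal D_M(a,a)^{1/2}\to0.$$
Moreover,
$$n^{-1}E\big(\Gamma^M_n(\tilde a)-\Gamma_n(a)\big)^2=v_M-2v+v+O(1/n)\to0$$
as $M,n\to\infty$. It follows that $\sqrt n(\hat\psi^{M_n}_n-\hat\psi_n)\to0$ in $L^2$, and hence that $V_{M_n}\to V$.

**Maximum likelihood.** Let $M=M_n$, and let $\Omega_c$ consist of the bins whose probability is at least $n^{-3}$ under every $F^*_{jc}$. Dividing the simplex into cubes of side $n^{-5}$ shows that the set of all histograms has complexity $K_n=CM\log n=o(\sqrt n)$.

By Lemma 5(a), with probability tending to one, every maximiser $\hat\eta$ satisfies $n\delta(\hat\eta)^2\le C_0K_n$. In particular, its transition matrix has positive entries. The paths (1) in the binned least favourable directions therefore stay in the model for small $|u|$, so their scores vanish at $\hat\eta$. By (6),
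$$\psi(\hat\eta)=\hat\psi^M_n+O_P(K_n/n)=\hat\psi_n+o_P(n^{-1/2}).$$

**Posterior.** Let $p^*$ be a vector of true bin probabilities. Consider the vectors $(1-1/n)p^*+p/n$, where $p$ is a probability vector with entries at least $1/(2M)$. Both the volume of this set and the Dirichlet density on it are at least $e^{-CM\log n}$. Hence $\int L\,d\Pi\ge e^{-K_n}L(\eta^*)$, after enlarging the constant in $K_n$. By Lemma 5(a), the set $\mathcal G_n=\{n\delta^2\le C_0K_n,\ L>0\}$ has posterior mass tending to one.

Let $T_y$ be the map (1) with $u=n^{-1/2}$, in the combination of binned least favourable directions with coefficients $V_M^{-1}Vy$. It shifts $W$ by exactly $Vy$. By (11), with total mass $\alpha M$, it changes the prior on the histograms by a factor $\exp(O(M/\sqrt n))\to1$.

Lemma 3 with $\bar a=a$, together with (5) and (6), gives (10) with $y\cdot W$ replaced by $(V_M^{-1}Vy)\cdot W$. This already implies that $W$ is tight. Since $V_M\to V$, we may restrict $\mathcal G_n$ to $|W|\le R_n$, with $R_n\to\infty$ slowly enough that (10) holds as stated. Lemma 6 completes the proof. ∎
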